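\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cx}{\mathbb C^n_\times}
\newcommand{\cG}{c_{\operatorname{Gr}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ac}{\mathcal A}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{The strong Viterbo conjecture without continuous symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Normalized symplectic capacities are known to coincide on monotone toric domains and on $S^1$-invariant convex domains. We show in two ways, in every dimension, that the continuous symmetry is not needed. First, the capacities coincide on a whole $C^2$-neighborhood of each strictly monotone toric domain, and of each $S^1$-invariant convex domain of positive curvature. Second, for each $n$ and all sufficiently large $k$, they coincide on every convex body in $\C^n$ that is invariant under multiplication by $e^{2\pi i/k}$. The second result requires no smoothness and no curvature bound.
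\end{abstract}

\section{Introduction}

Write $X\hookrightarrow X'$ when one domain in $\R^{2n}=\C^n$ embeds symplectically into another. Set $B^{2n}(r)=\{\pi|z|^2\le r\}$ and $Z^{2n}(r)=\{\pi|z_1|^2\le r\}$. The \emph{Gromov width} and the \emph{cylindrical capacity} are
\[
\cG(X)=\sup\{r\mid B^{2n}(r)\hookrightarrow X\},\qquad c_Z(X)=\inf\{r\mid X\hookrightarrow Z^{2n}(r)\}.
\]
A \emph{normalized symplectic capacity} is monotone under embeddings, scales quadratically, and takes the value $1$ on $B^{2n}(1)$ and $Z^{2n}(1)$. Gromov's nonsqueezing theorem gives $\cG\le c_Z$, and every normalized capacity lies between the two. So the normalized capacities of $X$ coincide exactly when
\begin{equation}\label{eq:V}
\cG(X)=c_Z(X).
\end{equation}
The strong Viterbo conjecture predicted \eqref{eq:V} for all convex $X$. Haim-Kislev and Ostrover \cite{HKO} disproved it, and the problem is now to find the hypotheses under which \eqref{eq:V} does hold.

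By a \emph{star-shaped domain} we mean a set $X=\{H\le\frac12\}$, where $H$ is smooth and positive on $\C^n\setminus\{0\}$ and $H(rz)=r^2H(z)$ for $r>0$. The $C^2$ topology on such domains is that of the restrictions of $H$ to the unit sphere. The domain is \emph{$S^1$-invariant} if $H(e^{it}z)=H(z)$, and \emph{toric} if $H=f(\frac12|z_1|^2,\dots,\frac12|z_n|^2)$. A toric domain is \emph{monotone} if every $\partial_jf$ is nonnegative on $\R^n_{\ge0}\setminus\{0\}$, and \emph{strictly monotone} if every $\partial_jf$ is positive there.

Gutt, Hutchings and Ramos \cite[Thm.\ 1.7]{GHR} proved \eqref{eq:V} for monotone toric domains in $\R^4$, and Cristofaro-Gardiner and Hind \cite{CGH} extended this to all dimensions. It also holds for $S^1$-invariant convex domains, by an argument of Ostrover \cite[Prop.\ 1.4]{GHR}, for $S^1$-invariant dynamically convex domains in $\R^4$ \cite{MRV}, and for Lagrangian products of centrally symmetric convex bodies \cite{polar,SLP}. Without any symmetry, Abbondandolo, Benedetti and Edtmair \cite{ABE} proved \eqref{eq:V} for domains $C^2$-close to the round ball. Our first result removes the symmetry from the toric theorem and from Ostrover's.

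\begin{theorem}\label{thm:open}
(proved in \S\ref{sec:pert} and \S\ref{sec:toric})
Let $X_*\subset\R^{2n}$ be either
\begin{description}
\item{(a)} a strictly monotone toric domain, or
\item{(b)} an $S^1$-invariant convex domain whose boundary is smooth and has positive curvature.
\end{description}
Then all normalized symplectic capacities coincide on every star-shaped domain in some $C^2$-neighborhood of $X_*$.
\end{theorem}

\begin{remark}
Equality \eqref{eq:V} passes to $C^0$ limits, and every monotone toric domain is such a limit of strictly monotone ones. So Theorem~\ref{thm:open} contains the toric theorems of \cite{GHR,CGH}. For the round ball it is the capacity theorem of \cite{ABE}. The examples in \cite{ABE} show that $C^2$ cannot be replaced by $C^1$.
\end{remark}

Haim-Kislev and Ostrover asked how much symmetry makes a convex body satisfy Viterbo's volume inequality $c(X)^n\le n!\operatorname{Vol}(X)$, which follows from \eqref{eq:V}. For bodies invariant under $e^{2\pi i/k}$ with $k\ge3$, the bound $c_Z/\cG\le\frac k\pi\tan\frac\pi k$ appears in \cite[Rmk.\ 1.5]{GHR}. Chaidez and Tanny \cite{CT} recently obtained the first sharp result for a finite group. They proved the volume inequality, for the minimal action, for convex bodies in $\R^4$ invariant under the quaternion group, and asked whether the Gromov width equals the minimal action for these bodies. Our second result is, as far as we know, the first in which a finite symmetry group forces \eqref{eq:V} by itself. It is not perturbative, and it applies for instance to polytopes.

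\begin{theorem}\label{thm:finite}
(proved in \S\ref{sec:ball} and \S\ref{sec:cyl})
For each $n$ there is an integer $k_0(n)$ with the following property. If $k\ge k_0(n)$ and $X\subset\C^n$ is a compact convex domain with $e^{2\pi i/k}X=X$, then all normalized symplectic capacities of $X$ coincide.
\end{theorem}

\begin{corollary}
For such $X$, every normalized capacity $c$ satisfies $c(X)^n\le n!\operatorname{Vol}(X)$.
\end{corollary}

\begin{remark}
The statement one would most like is Theorem~\ref{thm:finite} for every $k\ge3$. We do not prove this, and we do not know whether $k_0$ can be taken independent of $n$. The dimension enters only through the construction of the ball: the cylinder of \S\ref{sec:cyl} exists once $k$ exceeds an absolute constant. For $k=1$ the statement is false \cite{HKO}, and for $k=2$ even the volume inequality is open. We also do not know whether ``strictly'' can be omitted from Theorem~\ref{thm:open}(a).
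\end{remark}

The proofs use no holomorphic curves, and several of their ingredients are borrowed. The reduction to the first Fourier mode is in the style of Amann and Zehnder \cite{AZ}. Combining such a reduction with averaging and Moser's method is the strategy of \cite{AB,ABE} near the ball, and Lemma~\ref{lem:moser} is a version of it. We use Clarke's dual action principle \cite{Clarke}, and \S\ref{sec:toric} refines the embedding of \cite{CGH}. Cylinders around a closed characteristic were built in \cite{Edtmair,AB,ABE}, and in $\R^4$ the upper bound on $c_Z$ in Theorem~\ref{thm:finite} also follows from \cite{AEK}. The main new steps are the smoothing at a variable scale in \S\ref{sec:ball} and the hypersurface constructed in \S\ref{sec:cyl}.

\subsection*{Organization of the paper}

In \S\ref{sec:loops} we give a criterion for a family of approximate closed characteristics to produce a symplectic ball. In \S\ref{sec:pert} we prove that \eqref{eq:V} persists under perturbation when two conditions hold, and in \S\ref{sec:toric} we check these conditions for toric domains. The two inequalities that make up Theorem~\ref{thm:finite} are proved in \S\ref{sec:ball} and \S\ref{sec:cyl}.

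\section{Balls from families of loops}\label{sec:loops}

Let $u\cdot v$ be the real inner product, $\omega(u,v)=iu\cdot v$, and $\lambda=\frac12\omega(z,dz)$. The Hamiltonian vector field of $H$ is $i\nabla H$. Put $H_0=\frac12|z|^2$ and $\Theta=i\nabla H_0$. A bar over a function or form denotes its average under the action $z\mapsto e^{it}z$.

Loops are parametrized by $\R/2\pi\Z$, and $\av{\cdot}$ denotes the mean over $t$. We set $A(z)=\frac12\av{z\cdot(-i\dot z)}$, so that $z$ has action $2\pi A(z)$. If $v$ has mean zero and period $2\pi/k$, then
\begin{equation}\label{eq:sup}
\sup|v|\le\frac{2\pi}{k}\av{|\dot v|}.
\end{equation}

Write $\Cx=\C^n\setminus\{0\}$. A map on $\Cx$ is \emph{homogeneous} if it commutes with positive dilations. A function or form is homogeneous if dilation by $r$ multiplies it by $r^2$. Homogeneous vector fields are complete, so Moser's method applies to homogeneous forms.

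\begin{lemma}\label{lem:fill}
Let $\psi$ be joined to the identity by a smooth path of homogeneous symplectomorphisms of $\Cx$. If $X$ is star-shaped, then $X\hookrightarrow\psi(X\setminus\{0\})\cup\{0\}$.
\end{lemma}

\begin{proof}
The path is generated by homogeneous Hamiltonians. Cutting them off near the origin gives a symplectomorphism of $\C^n$ that equals $\psi$ outside a small ball in $X$.
\end{proof}

\begin{lemma}\label{lem:moser}
Let $X=\{H\le\frac12\}$ be star-shaped. Let $\Psi:\Cx\to\Cx$ be smooth and homogeneous with $|d\Psi-I|\le\frac1{10}$, and let $G,D$ be smooth homogeneous functions with $H\circ\Psi=G-D$. Set
\[
\Ac=\overline{(\Psi^*\lambda)(\Theta)},\qquad\beta=\iota_\Theta\Psi^*\omega+dG,
\]
and let $\sigma$ be the $1$-form with $\bar\sigma=0$ and $L_\Theta\sigma=\beta-\bar\beta$. If
\begin{equation}\label{eq:crit}
2|\sigma|\,(|\beta|+|dD|)\le\Ac-\bar G+D
\end{equation}
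everywhere, then $\cG(X)\ge\pi$.
\end{lemma}

\begin{proof}
The map $\Psi$ is a diffeomorphism. Let $\omega_1=\Psi^*\omega$ and $\omega_0=\overline{\omega_1}$, so that $\iota_\Theta\omega_0=-d\Ac$. We have $L_\Theta\omega_1=d\beta$ and $\beta(\Theta)=\Theta G$. Comparing $\Theta$-derivatives and averages gives
\[
\omega_1-\omega_0=d\sigma,\qquad\sigma(\Theta)=G-\bar G.
\]
The forms $\omega_s=(1-s)\omega_0+s\omega_1$ are within $\frac12$ of $\omega$. So $\iota_{V_s}\omega_s=-\sigma$ defines a vector field with $|V_s|\le2|\sigma|$, and its flow satisfies $\phi_s^*\omega_s=\omega_0$.

Put $G_s=(1-s)\Ac+s(G-D)$. Then $dG_s=-\iota_\Theta\omega_s+s(\beta-dD)$, and hence
\begin{align*}
\partial_sG_s+dG_s(V_s)&=G-D-\Ac-\sigma(\Theta)+s(\beta-dD)(V_s)\\
&=\bar G-\Ac-D+s(\beta-dD)(V_s)\le0
\end{align*}
by \eqref{eq:crit}. Thus $H\circ\Psi\circ\phi_1\le\Ac$.

Next apply Moser's method to the segment from $\lambda$ to $\overline{\Psi^*\lambda}$. This gives an $S^1$-equivariant homogeneous diffeomorphism $\chi$ with $\chi^*\omega_0=\omega$. Equivariance implies $d(\Ac\circ\chi)=dH_0$, so $\Ac\circ\chi=H_0$. Therefore $\psi=\Psi\circ\phi_1\circ\chi$ is symplectic and $H\circ\psi\le H_0$.

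Running the construction of $\psi$ for $\operatorname{id}+r(\Psi-\operatorname{id})$ and $H_0+r(G-H_0)$, with $r\in[0,1]$, joins $\psi$ to the identity. Now use Lemma~\ref{lem:fill}.
\end{proof}

Note that $\Ac(x)$ is the value of $A$ on the loop $t\mapsto\Psi(e^{it}x)$. If $\beta$ is invariant under $e^{2\pi i/k}$ for some $k\ge1$, then \eqref{eq:sup} gives
\begin{equation}\label{eq:sigma}
|\sigma|\le\frac{2\pi}k\,\overline{|\beta-\bar\beta|}.
\end{equation}

Our loops will come from the following equation. Given a Hamiltonian $H$ and a point $x$, we look for a loop $z$ and a vector $\xi\in\C^n$ with
\begin{equation}\label{eq:red}
z(t)=e^{it}(x+v(t)),\qquad\av v=0,\qquad\dot z=i\nabla H(z)+ie^{it}\xi.
\end{equation}
At a solution, the first variation of $A(z)-\av{H(z)}$ vanishes in the variable $v$ and equals $\xi$ in the variable $x$. Moreover,
\begin{equation}\label{eq:iota}
\omega(\dot z(0),u)=-\nabla H(z(0))\cdot u-\xi\cdot u\qquad\text{for all }u\in\C^n.
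\end{equation}

\section{Perturbations of invariant domains}\label{sec:pert}

Let $X_*=\{H_*\le\frac12\}$ be an $S^1$-invariant star-shaped domain. Scale it so that $H_*\le H_0$, with equality on a nonempty subset $K$ of the unit sphere. Write $z=(z_1,z')$. We consider two conditions on a point $x\in K$.
\begin{description}
\item{(N)} The real linear map $i\nabla^2(H_*-H_0)(x)$ has no eigenvalue in $i\Z\setminus\{0\}$.
\item{(Z)} There are $\kappa>0$ and a symplectomorphism $\varphi$ of $\C^n$ that takes $X_*$ into $\{|z_1|^2\le1-\kappa|z'|^2\}$ and takes the circle $S^1x$ to $\{|z_1|=1,\ z'=0\}$.
\end{description}

\begin{proposition}\label{prop:pert}
If (N) and (Z) hold at every point of $K$, then \eqref{eq:V} holds in a $C^2$-neighborhood of $X_*$.
\end{proposition}

\begin{proof}
Let $X=\{H\le\frac12\}$ run through a sequence converging to $X_*$ in $C^2$. It is enough to prove \eqref{eq:V} along a subsequence. All limits below refer to this sequence.

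\emph{Step 1: the ball.} With $U=H-H_0$, equation \eqref{eq:red} reads
\[
\dot v=ie^{-it}\nabla U(e^{it}(x+v))+i\xi.
\]
For $H=H_*$ it has the solution $v=0$, $\xi=\nabla(H_0-H_*)(x)$. The linearization there is
\[
(v,\xi)\mapsto\dot v-i\nabla^2(H_*-H_0)(x)v-i\xi.
\]
By (N), this is an isomorphism onto the space of continuous loops for all $x$ in a compact invariant neighborhood $N$ of $K$ in the sphere.

For $H$ near $H_*$, the implicit function theorem gives a unique nearby solution $(v_x,\xi(x))$ for each $x$ in the cone over $N$. It is smooth in $x$ and continuous in $H$. We have $v_x\to0$ and $\xi\to\nabla(H_0-H_*)$, together with their first derivatives in $x$. By uniqueness the loops $z_x$ are homogeneous in $x$ and satisfy $z_{e^{i\theta}x}(t)=z_x(t+\theta)$. The invariant function
\[
S(x)=A(z_x)-\av{H(z_x)}
\]
has gradient $\xi$, so it converges to $H_0-H_*$ in $C^2$.

For the Hamiltonian $rH_*$ we have $\min_NS=\frac12(1-r)$. By the intermediate value theorem, we may therefore multiply $H$ by a constant tending to $1$ and assume that $\min_NS=0$. This rescaling does not affect \eqref{eq:V}.

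Choose an invariant cutoff $\chi$, constant on rays, that is supported in the interior of $N$ and equals $1$ near a smaller invariant neighborhood $N'$ of $K$. We apply Lemma~\ref{lem:moser} with
\[
\Psi(x)=x+\chi(x)v_x(0),\qquad G=H\circ\Psi,\qquad D=0.
\]
On $N'$ we have $\Ac-\bar G=S$, and \eqref{eq:iota} gives $\beta=-\xi\cdot d\Psi$ and $\bar\beta=-\xi\cdot dx$. Hence $|\beta|\le2|\xi|$, and $|\sigma|=o(1)|\xi|$ by \eqref{eq:sigma}. Since $S\ge0$ over $N$ and $S$ is bounded in $C^2$, we have $|\xi|^2\le CS$ on $N'$ with $C$ uniform. So \eqref{eq:crit} eventually holds on $N'$.

On the rest of the sphere, $\Ac-\bar G$ converges uniformly to $H_0-H_*$, which has a positive lower bound there. Also $\beta$ converges to the invariant form $d(H_*-H_0)$, so $\sigma\to0$. Thus \eqref{eq:crit} eventually holds everywhere, and $\cG(X)\ge\pi$.

\emph{Step 2: the cylinder.} A zero of $S$ in $N$ lies close to $K$. It is therefore a critical point, so $\xi=0$ there. This gives a $2\pi$-periodic orbit of $H$, and hence a closed characteristic of action $\pi$ on $\partial X$. Along a subsequence, these characteristics converge in $C^1$ to a circle $S^1x$ with $x\in K$.

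Apply the map $\varphi$ from (Z), and write $z_1=\sqrt{2h}\,e^{i\theta}$. Near the circle, $\varphi(X_*)$ is the region under a graph $h=F_*(\theta,z')$, and $\nabla^2_{z'}F_*(\theta,0)\le-\kappa$. So there is a fixed neighborhood $W$ of the circle in which $\varphi(X)$ eventually equals $\{h\le F(\theta,z')\}$ with $F$ concave in $z'$. Outside any smaller fixed neighborhood of the circle, $h$ is eventually bounded on $\varphi(X)$ by a fixed constant less than $\frac12$.

Parametrize the characteristic as $z'=w(\theta)$, so that $w\to0$ in $C^1$. It satisfies $\omega(\dot w,\cdot)=d_{z'}F$. Concavity then gives
\begin{equation}\label{eq:tangent}
F(\theta,z')\le F(\theta,w)+\omega(\dot w,z'-w).
\end{equation}
Since the action is $\pi$, there is a periodic function $q$ with
\[
\dot q=F(\theta,w)+\tfrac12\omega(w,\dot w)-\tfrac12,
\]
and we may take $q\to0$ in $C^1$. The time-one map of the Hamiltonian $P=\omega(w(\theta),z')+q(\theta)$ is
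\[
(\theta,h,z')\mapsto\bigl(\theta,\ h-F(\theta,w)-\omega(\dot w,z'-w)+\tfrac12,\ z'-w\bigr).
\]
By \eqref{eq:tangent}, it takes $\varphi(X)\cap W$ into $\{h\le\frac12\}$.

Multiply $P$ by a fixed cutoff that is supported in $W$ and equals $1$ near the circle. The product tends to $0$ in $C^1$, so its flow tends uniformly to the identity. Points of $\varphi(X)$ near the circle follow the flow of $P$, and the remaining points stay in $\{h<\frac12\}$. Hence $c_Z(X)\le\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}(b)]
At $x\in K$ we have $0\le\nabla^2(H_0-H_*)<I$, which implies (N). After a unitary change of coordinates, $x=(1,0)$. Along the line $\C x$, the functions $H_*$ and $H_0$ agree to first order. Uniform convexity then gives $H_*(z_1,z')\ge\frac12|z_1|^2+\frac\kappa2|z'|^2$ for some $\kappa>0$, which is (Z).
\end{proof}

\section{Toric domains}\label{sec:toric}

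To verify (Z) we sharpen the planar maps used in \cite{CGH}, so that the resulting cylinder touches the domain along a single circle. Write $N(w)=\frac12|w|^2$ for $w\in\C$.

\begin{lemma}\label{lem:planar}
Given $a,R,\delta>0$, there is a Hamiltonian isotopy $(g^s)_{0\le s\le1}$ of $\C$, starting at the identity, such that for $|w|\le R$,
\[
N(g^s(w))\le N(w)+a+\delta,\qquad-\delta|w|\le N(g^1(w))-a\le N(w)+\delta|w|.
\]
\end{lemma}

\begin{proof}
Let $0<\epsilon\ll\eta\ll1$, and write $w=p+iq$. Choose $\chi(p)\in[0,1]$ equal to $0$ for $p\le-\epsilon$ and to $1$ for $p\ge0$. Choose $b(q)$ with $b(0)=0$, $b'(0)=1$, $-\epsilon\le b'\le1$ and $|\chi'(p)b(q)|\le\epsilon$. Along the flow of $\chi(p)b(q)$,
\[
\dot N=-p\chi b'+q\chi'b\le\epsilon(1+2|w|),
\]
and points of $[0,\infty)$ move left with unit speed. So in time $R+1$ this flow moves the disk $|w|\le R$ off the ray $[0,\infty)$, while increasing $N$ on the disk by less than $\eta$.

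Follow it by the maps $(N,\theta)\mapsto(N+sa,\theta)$ of the slit plane, extended from the image of the disk to a Hamiltonian isotopy of $\C$. The resulting map $g$ satisfies $a<N(g(w))<N(w)+a+\eta$ on the disk.

The small disk $|w|\le2\eta/\delta$ is now embedded in the annulus $\{|N-a|<2\eta\}$. The formula $(N,\theta)=(a+\delta p/4,\,4q/\delta)$ defines a second symplectic embedding of the small disk into this annulus. Any two symplectic embeddings of a closed disk into a connected open surface differ by a compactly supported Hamiltonian isotopy. So we may finish with an isotopy, supported in the annulus, that turns $g$ into the second embedding.

The bounds on $g^1$ are clear on the small disk. Elsewhere they follow from $2\eta\le\delta|w|$. Throughout the isotopy, $N$ increases by less than $a+2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}(a)]
Write $H_*=f(\mu)$ with $\mu_j=N(z_j)$. The partial derivatives of $f$ lie between positive constants $c_0\le1$ and $C$. Let $x\in K$ and $a=\mu(x)$. Then $f(a)=\sum a_j=\frac12$. Since $f\le\sum\mu_j$, we have $\partial_jf(a)=1$ if $a_j>0$, and $\partial_jf(a)\in[c_0,1]$ if $a_j=0$.

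The flow of $H_*-H_0$ rotates $z_j$ with angular velocity $\partial_jf(\mu)-1$. So its linearized generator at $x$ is nilpotent on the coordinates with $a_j>0$. On each other coordinate it is a rotation with velocity in $(-1,0]$. This proves (N).

For (Z), assume that $a_1>0$ and $X_*\subset\{|z|\le R\}$. Fix a small $\kappa>0$, and then a small $\delta>0$. On $\{z_1\ne0\}$, the functions $H_0$, $\arg z_1$ and $y=z'\bar z_1/|z_1|$ are symplectic coordinates. Let $g^s=g_2^s\times\dots\times g_n^s$, where $g_j^s$ comes from Lemma~\ref{lem:planar} for $a_j,R,\delta$ if $a_j>0$, and is the identity otherwise. Let $P_s(y)$ generate $g^s$.

Let $\Phi$ be the time-one map of $\chi(\mu_1)P_s(y)$, where $\chi=0$ near $0$ and $\chi=1$ on $[a_1/2,\infty)$. This Hamiltonian is $S^1$-invariant, so its flow preserves $|z|$.

Suppose that $|z|\le R$ and $\mu_1(z)\ge\frac12-\kappa b$, where $b=\frac12|z'|^2$. By the first bound in Lemma~\ref{lem:planar}, along the trajectory of $z$ we have
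\[
\mu_1\ge\tfrac12-\kappa b-\sum_{j\ge2}(a_j+\delta)>a_1/2.
\]
So $y(\Phi(z))=g^1(y(z))$. Write $\mu(\Phi(z))=a+I$. We claim that $f(a+I)>\frac12$ whenever $\mu_1(z)>\frac12-\kappa b$.

Because $\partial_1f>0$, it suffices to show that $f(a+I)\ge\frac12$ when $\mu_1(z)=\frac12-\kappa b$. In that case $\sum I_j=(1-\kappa)b$. By Lemma~\ref{lem:planar}, the negative parts of the $I_j$ sum to at most $\kappa b+C\delta\sqrt b$, and $|I|\le C(b+\delta\sqrt b)$. Here and below, $C$ is independent of $\kappa$ and $\delta$. Thus
\[
f(a+I)-f(a)\ge c_0(1-\kappa)b-C(\kappa b+\delta\sqrt b).
\]
For small $\kappa$, this is nonnegative once $b\ge C_1\delta^2$ with a suitable constant $C_1$. If instead $b\le C_1\delta^2$, we use that $I_j=N(z_j)$ whenever $a_j=0$. Taylor's formula then gives
\[
f(a+I)-f(a)\ge(1-\kappa)b-(1-c_0)b-C|I|^2\ge(c_0-\kappa-C\delta^2)\,b\ge0.
\]
This proves the claim, and so $\Phi^{-1}(X_*)\subset\{|z_1|^2\le1-\kappa|z'|^2\}$.

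Finally, $\Phi$ takes $\{|z_1|=1,\ z'=0\}$ to an $S^1$-orbit in $\mu^{-1}(a)$. Composing with an element of the torus, we may assume that this orbit is $S^1x$. So (Z) holds, and Proposition~\ref{prop:pert} applies.
\end{proof}

\section{The Gromov width under finite symmetry}\label{sec:ball}

Let $X=\{H\le\frac12\}$ be convex and invariant under $\zeta=e^{2\pi i/k}$, with $k$ large. By approximation, we may assume that $H$ is smooth with positive definite Hessian on $\Cx$. No estimate that determines $k_0$ will depend on this approximation. Let $H^*$ be the Legendre transform of $H$.

Call a loop \emph{symmetric} if $z(t+2\pi/k)=\zeta z(t)$. Equivalently, $z=e^{it}(x+v)$, where $v$ has mean zero and period $2\pi/k$. Following Clarke \cite{Clarke}, minimize $\av{H^*(-i\dot y)}$ over symmetric loops of Sobolev class $W^{1,2}$ with $A(y)=\frac12$. The functional is convex and coercive, and $A$ is weakly continuous, so a minimizer $\gamma$ exists. Rescale $X$ so that the minimum is $\frac12$. The Euler--Lagrange equation is then $\nabla H^*(-i\dot\gamma)=\gamma$. Hence
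\begin{gather}
\dot\gamma=i\nabla H(\gamma),\qquad H(\gamma)=\tfrac12,\label{eq:gamma}\\
\av{H^*(-i\dot y)}\ge A(y)\quad\text{for every symmetric loop }y.\label{eq:clarke}
\end{gather}
Theorem~\ref{thm:finite} follows from the two inequalities $\cG(X)\ge\pi$ and $c_Z(X)\le\pi$, which are Propositions~\ref{prop:ball} and~\ref{prop:cyl}.

The convex hull of the points $\zeta^jx$ contains $\cos(\pi/k)e^{it}x$ for every $t$. Taking $y=e^{it}x$ in \eqref{eq:clarke} therefore gives
\begin{equation}\label{eq:cos}
H^*\ge\cos^2(\pi/k)H_0,\qquad H\le\cos^{-2}(\pi/k)H_0.
\end{equation}

\begin{proposition}\label{prop:ball}
If $k$ is sufficiently large in terms of $n$, then $\cG(X)\ge\pi$.
\end{proposition}

In the rest of this section, $C$ denotes constants that depend only on $n$. Fix $\epsilon\in(0,1)$ and replace $H$ by $(1-\epsilon)H$. Then \eqref{eq:cos} remains true, and \eqref{eq:clarke} improves to $(1-\epsilon)\av{H^*(-i\dot y)}\ge A(y)$. It suffices to prove $\cG\ge\pi$ for this slightly larger domain, under a condition on $k$ that does not involve $\epsilon$.

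\begin{lemma}\label{lem:primal}
Let $z$ be a symmetric loop, and put $R=\nabla H(z)+i\dot z$. Then
\[
(1+\epsilon)\av{H(z)}\le A(z)-\tfrac12|\av{e^{-it}R}|^2+\frac Ck\av{|R|}^2.
\]
\end{lemma}

\begin{proof}
Let $y$ be the symmetric loop with $-i\dot y=\nabla H(z)$. We have $H^*(\nabla H)=H$ and $z\cdot\nabla H(z)=2H(z)$, so
\[
A(y-z)=A(y)-2\av{H(z)}+A(z)\le A(z)-(1+\epsilon)\av{H(z)}.
\]
Write $y-z=e^{it}(u+v)$ with $u$ constant and $\av v=0$. Then $R=e^{it}(u+v-i\dot v)$. Hence $u=\av{e^{-it}R}$, and \eqref{eq:sup} gives $\sup|v|\le\frac Ck\av{|R|}$. Finally, $A(y-z)=\frac12|u|^2+\frac12\av{e^{it}v\cdot R}$.
\end{proof}

We have no bound on the Hessian of $H$, so we smooth $H$ at a scale that will depend on the loop. Let $\Gamma$ be the probability density on $\R^{2n}$ proportional to $(1+|u|^2)^{-n-2}$. It has a finite second moment. Define
\[
H^\delta(z)=\int H(z+\delta u)\Gamma(u)\,du,\qquad D(z,\delta)=H^\delta(z)-H(z).
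\]
These functions are $\zeta$-invariant, and homogeneous jointly in $(z,\delta)$. By \eqref{eq:cos}, $D\le C(|z|^2+\delta^2)$.

\begin{lemma}\label{lem:smooth}
The following hold.
\begin{description}
\item{(a)} The function $D/\delta$ is nonnegative and nondecreasing in $\delta$.
\item{(b)} $|\nabla H^\delta-\nabla H|+|\partial_\delta H^\delta|\le CD/\delta$, and $|\nabla^2H^\delta|+|\partial_\delta\nabla H^\delta|\le CD/\delta^2$.
\item{(c)} If $|\tilde z-z|\le\delta$, then $D(\tilde z,\delta)\le CD(z,\delta)$ and $|\nabla H(\tilde z)-\nabla H(z)|\le CD(z,\delta)/\delta$.
\end{description}
\end{lemma}

\begin{proof}
Fix $z$, and let $f$ be $H$ minus its tangent affine function at $z$. Then $f$ is convex and nonnegative, $f(z)=0$, and $D(z,\delta)=\int f(z+\delta u)\Gamma(u)\,du$. This gives (a).

For $j\le2$, each derivative of order $j$ in $(u,\delta)$ of the kernel $\delta^{-2n}\Gamma(u/\delta)$ is bounded by $C\delta^{-j}$ times the kernel itself. Since $f\ge0$, this gives (b).

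The first part of (c) follows by integrating $|\nabla D|\le CD/\delta$. For the second part, the mean value inequality for convex functions gives $f\le CD(z,\delta)$ on the ball of radius $2\delta$ about $z$. By convexity, $|\nabla f|\le CD(z,\delta)/\delta$ on the ball of radius $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
We use a constant $M=M(n)\ge1$, to be fixed in Step 2, and take $k$ large compared with $M^2$.

\emph{Step 1: continuation in $\delta$.} Let $|x|=1$. We look for symmetric solutions of \eqref{eq:red} for the Hamiltonian $H^\delta$. These are the fixed points $v=T(v)$, where $T(v)$ is the mean-zero primitive of the mean-zero part of $i(e^{-it}\nabla H^\delta(z)-v)$. Put
\[
q=\av{D(z,\delta)}/\delta^2.
\]
By \eqref{eq:sup} and Lemma~\ref{lem:smooth}(b), the derivatives of $T$ with respect to $v$, $x$ and $\delta$ are at most $C(1+q)/k$ in the supremum norm.

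For $\delta=1$, the map $T$ is a contraction of $\{\sup|v|\le1\}$, and its fixed point has $\sup|v|\le C/k$ and $q\le C$. We take $M$ larger than this bound on $q$. By the implicit function theorem, the solution continues smoothly to smaller $\delta$ for as long as $q\le M$, and it satisfies
\begin{equation}\label{eq:dv}
\sup_t\,(|v|+|\partial_\delta v|+|d_xv|)\le CM/k.
\end{equation}
Denote it by $z_{x,\delta}$, and extend by homogeneity in $(x,\delta)$. Uniqueness gives $z_{e^{i\theta}x,\delta}(t)=z_{x,\delta}(t+\theta)$. The function
\[
E(x,\delta)=\av{H^\delta(z_{x,\delta})}-A(z_{x,\delta})
\]
satisfies
\begin{equation}\label{eq:E}
\nabla_xE=-\xi,\qquad\partial_\delta E=\av{\partial_\delta H^\delta(z_{x,\delta})}\ge0.
\end{equation}
Also $E(x,1)>-1$, because $A(z_{x,1})\le\frac12+C/k$.

\emph{Step 2: an a priori estimate.} Suppose that $q\le M$ on $[\delta,1]$ and that $E(x,\delta)\ge-\delta^2$. Write $z=z_{x,\delta}$. We first note that
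\begin{equation}\label{eq:allscales}
\av{D(z,\delta')}\le CM\delta'^2\qquad\text{for all }\delta'\ge\delta.
\end{equation}
For $\delta'\le1$, this follows from Lemma~\ref{lem:smooth}(c), since $|z-z_{x,\delta'}|\le\delta'$ by \eqref{eq:dv}. For $\delta'\ge1$, it follows from $D\le C(|z|^2+\delta'^2)$.

For $u\in\C^n$, consider the symmetric loop $z^u=z+2\delta e^{it}u$. Its residual $R^u=\nabla H(z^u)+i\dot z^u$ satisfies
\[
R^u+e^{it}\xi=\nabla H(z^u)-\nabla H^\delta(z)-2\delta e^{it}u.
\]
Apply Lemma~\ref{lem:smooth}(b) at scale $\delta$, and Lemma~\ref{lem:smooth}(c) at scale $\delta(1+2|u|)$. Together with \eqref{eq:allscales}, they give
\begin{equation}\label{eq:res}
\av{|R^u+e^{it}\xi|}\le CM\delta(1+|u|).
\end{equation}

We have $A(z)-\av{H(z)}=-E+q\delta^2\le(1+M)\delta^2$. So Lemma~\ref{lem:primal} for the loop $z$, combined with \eqref{eq:res} for $u=0$, gives
\begin{equation}\label{eq:xi}
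\epsilon\av{H(z)}+|\xi|^2\le CM^2\delta^2.
\end{equation}
Hence $\av{|R^u|}\le CM\delta(1+|u|)$. Now Lemma~\ref{lem:primal} for the loop $z^u$ gives
\[
\av{H(z^u)}\le A(z)+2\delta\,x\cdot u+2\delta^2|u|^2+\frac{CM^2}k\delta^2(1+|u|)^2.
\]
Integrating against the radial density $\Gamma$, we obtain
\[
\av{H^{2\delta}(z)}\le A(z)+(C+CM^2/k)\,\delta^2.
\]
On the other hand, $\av{H^\delta(z)}\ge A(z)-\delta^2$, and $D(z,\delta)\le H^{2\delta}(z)-H^\delta(z)$ by Lemma~\ref{lem:smooth}(a). Therefore
\[
q\le C_0+CM^2/k,
\]
where $C_0$ does not depend on $M$. We now fix $M\ge C_0+2$. For large $k$, the assumption $q\le M$ then improves to $q\le M-1$.

\emph{Step 3: the choice of scale.} By Step 2, the solution continues for as long as $E\ge-\delta^2$. Since $|z|\ge\frac12$, inequality \eqref{eq:xi} keeps $\delta$ away from zero during this continuation. So we reach a first value $\delta(x)\in(0,1)$ with
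\[
E(x,\delta(x))=-\delta(x)^2.
\]
By \eqref{eq:E}, $\partial_\delta(E+\delta^2)\ge2\delta$. Thus $\delta(x)$ is smooth, and $|d\delta|\le|\xi|/2\delta\le C$ by \eqref{eq:xi}. It is $S^1$-invariant, and it extends to $\Cx$ with $\delta(rx)=r\delta(x)$.

\emph{Step 4: the ball.} We apply Lemma~\ref{lem:moser} with
\[
\Psi(x)=z_{x,\delta(x)}(0),\qquad G(x)=H^{\delta(x)}(\Psi(x)),\qquad D(x)=D(\Psi(x),\delta(x)).
\]
By \eqref{eq:dv}, $|d\Psi-I|\le C/k$. By construction, $\Ac-\bar G=\delta^2$ and $\bar D\le M\delta^2$. By \eqref{eq:iota},
\[
\beta=-\xi\cdot d\Psi+(\partial_\delta H^\delta)(\Psi)\,d\delta.
\]
So Lemma~\ref{lem:smooth}(b) and \eqref{eq:xi} give $|\beta|+|dD|\le C(\delta+D/\delta)$. The form $\beta$ is $\zeta$-invariant, so $|\sigma|\le C\delta/k$ by \eqref{eq:sigma}. The left side of \eqref{eq:crit} is therefore at most $\frac Ck(\delta^2+D)$, while the right side equals $\delta^2+D$. Thus \eqref{eq:crit} holds for large $k$.
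\end{proof}

\section{The cylindrical capacity under finite symmetry}\label{sec:cyl}

We return to the Hamiltonian $H$ and the loop $\gamma$ of \eqref{eq:gamma}. In this section $\epsilon=k^{-1/2}$, and the constants $C$ and those implicit in $O(\cdot)$ are absolute.

\begin{proposition}\label{prop:cyl}
If $k$ exceeds an absolute constant, then $c_Z(X)\le\pi$.
\end{proposition}

The plan is to surround $X$ by a hypersurface that, near $\gamma$, is ruled by subspaces of the supporting hyperplanes along $\gamma$. We then deform this hypersurface outward to a standard cylinder.

\begin{proof}
\emph{Step 1: the shape of $\gamma$.} Write $\gamma=e^{it}(x+v)$. By \eqref{eq:gamma} and \eqref{eq:cos}, we have $|\dot\gamma|\le1+O(k^{-2})$ and $\gamma\cdot(-i\dot\gamma)=1$. Together with \eqref{eq:sup}, these give $|v|=O(k^{-1})$ and $|x|=1+O(k^{-1})$. Hence
\[
|\dot v|^2=|\gamma|^2+|\dot\gamma|^2-2=O(k^{-1}).
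\]
After a unitary change of coordinates, $x\in\R_{>0}\times\{0\}$. Then $\gamma=(\gamma_1,g)$ lies in $\C\times\C^m$, where $m=n-1$, and it is $O(\epsilon)$-close to $(e^{it},0)$ in $C^1$. The loop $g$ contains only the frequencies $1+jk$ with $j\ne0$. By convexity,
\begin{equation}\label{eq:support}
\ell_t(z):=\omega(z,\dot\gamma(t))\le1\quad\text{on }X,\qquad\ell_t(\gamma(t))=1.
\end{equation}

For $w\in\C^m$, put
\[
P_t(w)=\omega(w,g(t)),\qquad L_t(w)=\omega(w,\dot g(t))=\Re(e^{-it}\Lambda_t(w)).
\]
Here $\Lambda_t$ is a complex linear functional, which has mean zero and period $2\pi/k$ in $t$. All frequencies of $P_t(w)$ have absolute value at least $k-1$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:wirt}
|P_t(w)|\le C\epsilon\av{L(w)^2}^{1/2}.
\end{equation}

The common kernel of the $\Lambda_t$ is a complex subspace orthogonal to $\gamma$. It suffices to embed the projection of $X$ along this subspace, so we may assume that the kernel is zero. If this leaves $m=0$, then $X$ is the planar region of area $\pi$ bounded by $\gamma$, and we are done. So let $m\ge1$.

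From now on we measure vectors in $\C^m$ with the norm $\|w\|=\max_t|\Lambda_t(w)|$, and covectors with the dual norm. We have $\|\dot g\|=O(\epsilon^2)$, and hence $\|g\|=O(\epsilon^2)$. The dual unit ball is the convex hull of the functionals $\Re(e^{i\phi}\Lambda_t)$. It follows that
\begin{equation}\label{eq:poisson}
\|W\|\le C\epsilon^2\,\|\iota_W\omega\|\qquad\text{for }W\in\C^m.
\end{equation}

Let $(z_1,w)\in X$. Applying \eqref{eq:support} at the times $\theta+2\pi j/k$ gives
\[
|(1+O(\epsilon))z_1+\Lambda_\theta(w)|\le1/\cos(\pi/k),
\]
where the coefficient of $z_1$ depends only on $\theta$. Averaging over $\theta$ gives $|z_1|\le1+O(\epsilon)$. Consequently, on $X$,
\begin{equation}\label{eq:slack}
\|w\|\le3,\qquad\Re(e^{-it}z_1)+b_*(t,w)\le1+C\epsilon,
\end{equation}
where $b_*(t,w)=\max_\theta\Re(e^{-it}\Lambda_\theta(w))$. As a function of $t$, this is the support function of a planar convex set that contains $0$ and a point of modulus $\|w\|$. So $0\le b_*\le\|w\|$ and $\av{b_*}\ge\|w\|/\pi$. Also, $b_*$ is $1$-Lipschitz in $w$ and $\|w\|$-Lipschitz in $t$.

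\emph{Step 2: a hypersurface outside $X$.} Fix a small absolute constant $\rho$, and assume that $\epsilon$ is small in terms of $\rho$. We write $C_\rho$ for constants that depend on $\rho$. By smoothing Lipschitz functions, choose the following smooth functions.
\begin{itemize}
\item A function $s(w)\in[0,1]$, equal to $1$ for $\|w\|\le2\rho$ and to $0$ for $\|w\|\ge3\rho$, with $\|ds\|\le C/\rho$.
\item A function $\chi(w)\in[0,1]$, equal to $1$ for $2\rho\le\|w\|\le4$ and to $0$ for $\|w\|\le\rho$ and $\|w\|\ge8$, with $\|d\chi\|\le C\sqrt\chi/\|w\|$.
\item For $\rho\le\|w\|\le8$, a function $b(t,w)$ within $\rho^2$ of $\rho\,b_*/\|w\|$, with $|\partial_tb|\le C\rho$ and $\|d_wb\|\le C\rho/\|w\|$.
\end{itemize}
Put $\gamma_s=s\gamma+(1-s)(e^{it},0)$, where $s=s(w)$. Define
\[
y=(\tau ie^{it},w),\qquad l=\omega(y,\dot\gamma_s),
\]
where the real number $\tau$ is determined by $\omega(y,\gamma_s)=0$. Then $\tau=(1+O(\epsilon))sP$ and $l=sL+O(\epsilon\tau)$. Both vanish for $\|w\|\ge3\rho$. Using \eqref{eq:wirt}, we find
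\begin{equation}\label{eq:taul}
|l|\le C\rho,\qquad|\av l|\le C\epsilon,\qquad|\tau|\le C\epsilon\av{l^2}^{1/2},\qquad\|d_w\tau\|+\|d_wl\|\le C.
\end{equation}
Our hypersurface is parametrized by
\[
z(t,w)=u\gamma_s(t)+y,\qquad u=1-(1-\chi)l+\chi(2\rho^2-b).
\]
For $\|w\|\ge8$ it is the standard cylinder $(e^{it},w)$.

We claim that $z(t,w)$ never lies in the interior of $X$. For $\|w\|\ge4$, this follows from \eqref{eq:slack}. For $\|w\|\le4$, the definition of $u$ leaves two possibilities.

The first is that $s=1$ and $u\ge1-l$. Then $\ell_t(z)=u+l\ge1$, and \eqref{eq:support} applies.

The second is that $\|w\|\ge\rho$ and $u\ge1+2\rho^2-b\ge1+\rho^2-b_*$. Since $z=(ue^{it},w)+O(\epsilon)$, the point $z$ then violates \eqref{eq:slack}. This proves the claim.

\emph{Step 3: the induced $1$-form.} Differentiating $\omega(y,\gamma_s)=0$ gives $\omega(\gamma_s,dy)=\omega(y,d\gamma_s)$. Hence
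\[
\omega(z,dz)=\omega(y,dy)+2u\,\omega(y,d\gamma_s)+u^2\omega(\gamma_s,d\gamma_s)=\omega(w,dw)+F\,dt+Q\,ds,
\]
where
\begin{align*}
F&=\tau^2-l^2+(u+l)^2+u^2\bigl(\omega(\gamma_s,\dot\gamma_s)-1\bigr),\\
Q&=2u\,\omega(y,\partial_s\gamma_s)+u^2\omega(\gamma_s,\partial_s\gamma_s).
\end{align*}
This formula involves neither $du$ nor $\ddot\gamma$. That matters because we have no bound on $\ddot\gamma$.

We have $u+l=1+\chi(l+2\rho^2-b)$. The last term of $F$ is $O(\epsilon)$, and it vanishes unless $0<s<1$, in which case $\chi=1$. Since $\av b\ge\rho/\pi-\rho^2$, the estimates \eqref{eq:taul} give
\begin{equation}\label{eq:gain}
1-\av F\ge\tfrac12\av{l^2}+\tfrac12\rho\chi.
\end{equation}
Differentiating the formula for $F$ gives
\begin{equation}\label{eq:dF}
|F-1|+|d_wF(w)|\le C\rho,\qquad\|d_wF\|\le C_\rho(|l|+|\tau|+\sqrt\chi).
\end{equation}
On the support of $ds$ we have $\chi=1$ and $u=1+2\rho^2-b$. So there
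\begin{equation}\label{eq:Q}
|Q|+\|d_wQ\|\le C_\rho\epsilon,\qquad|\partial_tQ|\le C\rho.
\end{equation}

For $r\in[0,1]$, define
\[
2\alpha_r=\omega(w,dw)+(1+r(F-1))\,dt+rQ\,ds,\qquad\eta=d_wF-\partial_tQ\,ds.
\]
Then $d\alpha_r=\omega'_r+\frac r2\eta\wedge dt$, where $\omega'_r=\omega+\frac r2d_wQ\wedge ds$ is a $2$-form in the $w$ variables. By \eqref{eq:poisson} and \eqref{eq:Q}, $\omega'_r$ is nondegenerate. So the kernel of $d\alpha_r$ is spanned by $Y=\partial_t+W$, where
\begin{equation}\label{eq:W}
\iota_W\omega'_r=\tfrac r2\eta,\qquad\|W\|\le C\epsilon^2\|\eta\|.
\end{equation}
By \eqref{eq:dF} and \eqref{eq:Q},
\[
2\alpha_r(Y)=1+r(F-1)-\tfrac r2\eta(w)+O(C_\rho\epsilon)=1+O(\rho)>0.
\]
Thus every $\alpha_r$ is a contact form.

\emph{Step 4: the deformation is monotone.} Put
\[
D=1-\av F+\tfrac14(l^2-\av{l^2}).
\]
By \eqref{eq:gain},
\[
D\ge\tfrac14(l^2+\av{l^2})+\tfrac12\rho\chi,\qquad D\ge\tfrac12\av D.
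\]
With \eqref{eq:taul}, \eqref{eq:dF} and \eqref{eq:Q}, these bounds show that $\eta$, $Q\,ds$, $d_wF$ and $d_wD$ all have norm at most $C_\rho\sqrt D$.

Define $\kappa(t,w)$ by $\partial_t\kappa=1-F-D$ and $\kappa(0,w)=0$. This function is periodic in $t$ and vanishes for $\|w\|\ge8$. It satisfies $\|d_w\kappa\|\le C_\rho\av{\sqrt D}\le C_\rho\sqrt D$. By \eqref{eq:W},
\begin{equation}\label{eq:mono}
(2\partial_r\alpha_r+d\kappa)(Y)=-D+(Q\,ds+d_w\kappa)(W)\le-D+C_\rho\epsilon^2D\le0.
\end{equation}

\emph{Step 5: the embedding.} Write the points of $\{z_1\ne0\}$ as $\sqrt h\,(e^{it},w)$, so that $h=|z_1|^2$ and $\lambda=h\alpha_0$. The forms $\omega_r=d(h\alpha_r)$ agree with $\omega$ for $\|w\|\ge8$. So they extend to homogeneous symplectic forms on $\Cx$.

Let $\phi_r$ be the flow of the vector field $V_r$ defined by
\[
\iota_{V_r}\omega_r=-h\,\partial_r\alpha_r-\tfrac12d(h\kappa).
\]
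Then $\phi_r^*\omega_r=\omega$. Evaluating the defining equation on $Y$ and using \eqref{eq:mono} gives $dh(V_r)\,\alpha_r(Y)\ge0$. Hence $\phi_1$ maps $\{h\ge1\}$ into itself.

Define $\Psi(\sqrt h\,(e^{it},w))=\sqrt h\,z(t,w)$, and extend $\Psi$ by the identity over $\{z_1=0\}$. Then $\Psi^*\omega=\omega_1$, so $\Psi$ is a homogeneous local diffeomorphism. It therefore takes values in $\Cx$ and is a covering of $\Cx$. As $\Cx$ is simply connected, $\Psi$ is a diffeomorphism.

By Step 2, the symplectomorphism $\psi=\Psi\circ\phi_1$ maps $\{|z_1|\ge1\}$ into the complement of the interior of $X$. Thus $\psi^{-1}(X\setminus\{0\})\subset Z^{2n}(\pi)$.

It remains to join $\psi$ to the identity. For $\nu\in[0,1]$, replace the functions $s$, $u$ and $\kappa$ by $\nu s$, $1+\nu(u-1)$ and $\nu\kappa$, and recompute $\tau$ and $y$. The first bound in \eqref{eq:dF}, the bound $\|d_wF\|\le C_\rho$, and \eqref{eq:Q} still hold, so all the forms remain contact. The construction above then gives a path of homogeneous symplectomorphisms from the identity to $\psi$. Lemma~\ref{lem:fill} now yields $X\hookrightarrow Z^{2n}(\pi)$.
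\end{proof}

Propositions~\ref{prop:ball} and~\ref{prop:cyl} together prove Theorem~\ref{thm:finite}.

\begin{thebibliography}{99}

\bibitem{AB} A. Abbondandolo and G. Benedetti, \emph{On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. 33 (2023).

\bibitem{ABE} A. Abbondandolo, G. Benedetti and O. Edtmair, \emph{Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, arXiv:2312.07363.

\bibitem{AEK} A. Abbondandolo, O. Edtmair and J. Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, arXiv:2412.01777.

\bibitem{AZ} H. Amann and E. Zehnder, \emph{Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations}, Ann. Scuola Norm. Sup. Pisa 7 (1980).

\bibitem{CT} J. Chaidez and S. Tanny, \emph{The Pu inequality and the Viterbo conjecture with finite symmetry}, arXiv:2610.31906.

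\bibitem{Clarke} F. H. Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. 76 (1979).

\bibitem{CGH} D. Cristofaro-Gardiner and R. Hind, \emph{On the agreement of symplectic capacities in high dimension}, arXiv:2307.12125.

\bibitem{Edtmair} O. Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. 34 (2024).

\bibitem{GHR} J. Gutt, M. Hutchings and V. G. B. Ramos, \emph{Examples around the strong Viterbo conjecture}, arXiv:2003.10854.

\bibitem{HKO} P. Haim-Kislev and Y. Ostrover, \emph{A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

\bibitem{MRV} A. Melo, V. G. B. Ramos and A. Vicente, \emph{Symplectic capacities of $S^1$-invariant dynamically convex domains in $\R^4$}, arXiv:2606.02452.

\bibitem{polar} OpenAI, \emph{Symplectic balls in symmetric polar products}, preprint (2026), github.com/openai/math.

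\bibitem{SLP} \emph{Symmetric Lagrangian products and the Viterbo conjecture}, arXiv:2612.18952.

\end{thebibliography}

\end{document}
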